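\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lcal}{\mathcal L}
\newcommand{\ncal}{\mathcal N}
\newcommand{\pcal}{\mathcal P}
\newcommand{\bcal}{\mathcal B}
\newcommand{\acal}{\mathcal A}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Density of wandering domains]{Wandering domains are dense in the bifurcation locus of a parabolic fiber}
\author{Claude}
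\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the map $(z,w)\mapsto(z^2+c+w,\,w-w^2)$ has a wandering Fatou component for a dense set of parameters $c$ in the boundary of the Mandelbrot set. More generally, in every degree, a polynomial skew product with a simple parabolic invariant fiber is a limit of skew products with wandering domains, over the same base, as soon as its restriction to the fiber is unstable. No resonance or arithmetic condition on the coefficients is needed. The wandering domains come from an infinite sequence of delayed bifurcations. A Stokes phenomenon keeps an open set of orbits together during each delay, and an equidistribution argument leads it into the basin of the next cycle.
\end{abstract}

\maketitle

\section{Introduction}

By Sullivan's theorem \cite{Su}, every Fatou component of a rational function is preperiodic. Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR} showed that this fails for polynomial skew products
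$$F(z,w)=(f(z,w),g(w)).$$
They take $f(z,w)=p(z)+\frac{\pi^2}{4}w$, with $p$ and $g$ tangent to the identity at $0$, and obtain a wandering domain from an attracting fixed point of a Lavaurs map of $p$. Astorg, Boc Thaler and Peters \cite{ABP} obtained one from a Siegel fixed point, and Astorg and Boc Thaler \cite{AB} found explicit examples in degree two.

In all these examples the invariant fiber contains a parabolic point, and a coefficient of $F$ is tuned so that orbits pass by this point again and again with controlled phases. This leaves open where, among skew products, wandering domains actually occur. We show that they occur arbitrarily close to every bifurcation of the fiber map, and that no tuning of the perturbation is required.

\begin{thm}\label{thm:quad}
For every $a\neq0$, the set of parameters $c$ for which
$$(z,w)\mapsto(z^2+c+aw,\;w-w^2)$$
has a wandering Fatou component contains a dense subset of the boundary of the Mandelbrot set.
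\end{thm}

Now let $g(w)=w-w^2+O(w^3)$ be any polynomial of degree $d\ge2$. Let $\mathcal S_g$ be the space of skew products over $g$ for which $f$ has total degree $d$ and the coefficient of $z^d$ is $1$. These maps extend to endomorphisms of $\mathbb P^2$. Let $\mathcal W_g\subset\mathcal S_g$ consist of the maps having a wandering Fatou component over the parabolic basin of $0$.

\begin{thm}\label{thm:space}
The closure of $\mathcal W_g$ contains every $F\in\mathcal S_g$ for which $f(\cdot,0)$ lies in the bifurcation locus of monic polynomials of degree $d$. It contains no $F$ for which $f(\cdot,0)$ is hyperbolic.
\end{thm}

If hyperbolic polynomials are dense, as conjectured, this determines the closure of $\mathcal W_g$ exactly. The existence statements in both theorems follow from a result on one-parameter families.

\begin{thm}\label{thm:main}
Let $g$ be a polynomial such that $g(w)-w$ vanishes to order exactly $k+1\ge2$ at $0$. Let $F_c=(f_c,g)$ be a holomorphic family of polynomial skew products, parametrized by a domain in $\C$, with $f_c$ monic of degree $d\ge2$ in $z$ and
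$$f_c(z,w)=p_c(z)+a\,w^k\,\partial_cp_c(z)+O(w^{k+1}),\qquad a\ne0.$$
Assume that for at least one $c$, all critical points of all iterates of $p_c$ are simple. Then $F_c$ has a wandering Fatou component with bounded orbits, lying over the parabolic basin of $0$, for a dense set of $c$ in the bifurcation locus of $(p_c)$.
\end{thm}

The mechanism differs from the one above, and from the one used by Berger and Biebler \cite{BB} for H\'enon maps; compare \cite[Question 3.2]{Du}. Along an orbit of $F_c$ one composes the polynomials of parameters roughly $c+\mathrm{const}/n$. The orbit follows an attracting cycle, and keeps following it long after it has become repelling. Meanwhile the parameter crosses a gap and enters another hyperbolic component. We arrange that the orbit is caught by the new cycle when it is finally released, and that this happens infinitely often. The parameters are obtained by a nested construction and are not explicit.

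Section \ref{sec:overview} reduces the theorems to two propositions, which are proved in the remaining sections.

\section{Background and overview of results}\label{sec:overview}

\subsection{Skew products and bifurcation delay}

A Fatou component of $F$ with bounded orbits is eventually mapped over an attracting basin, a Siegel disk or a parabolic basin of $g$. Near attracting fibers, wandering domains have been excluded under various hypotheses \cite{Li,PS,Ji}, and for all unicritical maps by Ji and Shen \cite{JS}. Over Siegel disks they were recently excluded by Ye \cite{Ye}, after earlier work of Peters and Raissy \cite{PR}. Our results show that the parabolic case lies at the opposite extreme.

We use two classical tools. The first is parabolic implosion \cite{La,Sh,Ou}; for non-autonomous versions see \cite{ABDPR,ABP,ABi}. The second is delayed loss of stability in analytic slow-fast systems, studied by Neishtadt \cite{Ne} and, for maps, by Baesens \cite{Ba} and Fruchard and Sch\"afke \cite{FS}. Solving difference equations by contour integrals, and deducing exponential estimates from periodicity, are ideas from that theory.

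\subsection{Cusps}

A \emph{cusp of period $q$} of a holomorphic family $P_c(z)$ is a pair $(x,c)$ with
$$P_c^q(x)=x,\qquad \partial_zP_c^q(x)=1,\qquad \partial_z^2P_c^q(x)\ne0,\qquad\partial_cP_c^q(x)\neq0.$$
There are unique affine coordinates in the $z$-plane and the $c$-plane, called \emph{normalized}, in which the cusp is $(0,0)$ and
\begin{equation}\label{eq:normal}
P^q_c(z)=z+z^2+c+O(|z|^3+|cz|+|c|^2).
\end{equation}
In these coordinates we write $\pcal_r=\{0<|z|<r,\ |\arg(-z)|<\pi/4\}$. Fix a small absolute constant $\beta_0>0$, subject to the requirements of Section \ref{sec:slow}. A tangent vector $a$ to the parameter plane is \emph{well oriented} at the cusp if, in normalized coordinates,
$$-a=|a|e^{-i\beta}\ne0,\qquad 0<\beta<\beta_0.$$

Let $\ncal$ be the set of families holomorphic near $\{|z|\le4,\ |c|\le1\}$ whose uniform distance to $z^2+c$ on this bidisk is less than a small constant, fixed in Section \ref{sec:B}. Each $P\in\ncal$ has a unique cusp of period $1$ near $(1/2,1/4)$. A cusp of period $q$ of an arbitrary family is \emph{quadratic} if, after affine changes of $z$ and of $c$, the $q$-th iterate of the family restricts to an element of $\ncal$ having this cusp. We call that element a \emph{model} of the cusp.

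\subsection{Lavaurs maps}\label{sub:lav}

Let $P\in\ncal$, written in normalized coordinates, and put $f_0=P_0$. The curve of fixed points is parametrized by the multiplier. Thus $P_c$ has a fixed point of multiplier $e^{2\pi i\alpha}$ for
$$c=c(\alpha)=\pi^2\alpha^2(1+O(\alpha)).$$
Let $\Phi$ be the incoming Fatou coordinate and $\Psi$ the outgoing Fatou parametrization of $f_0$. They are normalized in Section \ref{sec:near}, and extended by their functional equations as far as the iterates are defined. Put
$$\lcal_\sigma(z)=\Psi(\Phi(z)-\sigma).$$
Lavaurs' theorem (see Lemma \ref{lem:lav}) says that $P_{c(\alpha)}^m\to\lcal_\sigma$ when $m\to\infty$ and $1/\alpha-m\to\sigma$. Hence for any $\sigma_*$, locally uniformly in $(z,\sigma)$,
$$P^m_c\to\lcal_\sigma\quad\text{for}\quad c=c\Big(\frac1{m+\sigma_*}\Big)-\frac{2\pi^2}{m^3}(\sigma-\sigma_*).$$
A vector $a$ in the $c$-plane corresponds to the vector $m^3b$ in the $\sigma$-plane, where
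$$b=-a/(2\pi^2).$$

The two equations defining a cusp are transverse. So a cusp $(x_*,\sigma_*)$ of period $q$ of the family $(\lcal_\sigma)$ gives \emph{associated cusps} $(x_m,c_m)$ of $P$, of period $mq$, with
$$x_m\to x_*,\qquad c_m=c(\alpha_m),\qquad 1/\alpha_m-m\to\sigma_*.$$
If $(x_*,\sigma_*)$ is quadratic and $b$ is well oriented there, then for large $m$ the cusp $(x_m,c_m)$ is quadratic and $a$ is well oriented there. Moreover the models converge, and so does the direction of $a$ in them.

For $\im\sigma>0$, Lemma \ref{lem:koenigs} provides a non-constant holomorphic map $\chi_\sigma$ on an upper half-plane, depending continuously on $(f_0,\sigma)$, such that
\begin{equation}\label{eq:chi}
\chi_\sigma(X+1)=f_0(\chi_\sigma(X)),\qquad\chi_\sigma(X-\sigma)=\lcal_\sigma(\chi_\sigma(X)).
\end{equation}

\begin{defi}
Let $0<\epsilon<1$. An \emph{$\epsilon$-target} for $(P,a)$ is a quadratic cusp $(x_*,\sigma_*)$ of $(\lcal_\sigma)$, of some period $q$, such that:
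\begin{enumerate}
\item[(T1)] $b$ is well oriented at this cusp, and $\im\sigma_*>0$;
\item[(T2)] for some $X_0$, a finite composition of the maps $f_0$ and $\lcal_{\sigma_*}$ sends $\chi_{\sigma_*}(\overline D(X_0,\epsilon))$ into the parabolic basin of $x_*$ for $\lcal_{\sigma_*}^q$;
\item[(T3)] in the torus $\C/(\Z+\sigma_*\Z)$, every real line of direction $b$ meets every open disk of radius $\epsilon/4$.
\end{enumerate}
\end{defi}

Only the direction of $a$ matters here. By \eqref{eq:chi}, we may take $\im X_0$ as large as we like.

\subsection{Propositions A and B}

A \emph{slow perturbation} of $P\in\ncal$ with velocity $a$ is a family $P_{c,t}(z)$, holomorphic for $\re t$ large, such that for some $\delta\in(0,1)$
$$P_{c,t}(z)=P_{c+a/t}(z)+O(|t|^{-1-\delta})$$
locally uniformly in $(z,c)$. Put $G_c(z,t)=(P_{c,t}(z),t+1)$. A compact set $K$ is \emph{trapped} by a cusp $(x,c)$ of period $q$ if there is $n_0$ with the following property: for every $r>0$, the $z$-projection of $G_c^{n_0+nq}(K)$ lies in the sector $\pcal_r$ of that cusp for all large $n$.

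\begin{lem}\label{lem:trap}
Let $f(z)=z+z^2+O(z^3)$, and let $r$ be small in terms of the implied constant. Suppose that $f_n=f+\gamma_n(1+e_n)$, where the constants $\gamma_n$ and functions $e_n$ satisfy
$$|\gamma_n|\le r^2/10,\qquad|\arg(-\gamma_n)|\le1/10,\qquad |e_n|\le1/10\ \text{ on }\pcal_r.$$
Then $f_n(\pcal_r)\subset\pcal_r$. If $\gamma_n\to0$, then $f_n\circ\dots\circ f_1\to0$ uniformly on $\pcal_r$.
\end{lem}

\begin{proof}
For $z\in\pcal_r$, both $f(z)$ and $\gamma_n(1+e_n(z))$ lie in the convex cone $|\arg(-z)|<\pi/4$. Moreover $|f_n(z)|\le|z|-|z|^2/2+2|\gamma_n|$.
\end{proof}

Our main technical result passes a trapped set from one cusp to the next.

\begin{propA}
Consider a slow perturbation of $P\in\ncal$ with well oriented velocity $a$, and an $\epsilon$-target for $(P,a)$. Let $K$ be trapped by the cusp of $P$, with $t$-projection contained in a disk $\overline D(W_0,\epsilon/4)$. Then $K$ is trapped by the associated cusp $(x_m,c_m)$ for infinitely many $m$.
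\end{propA}

The second proposition is one-dimensional.

\begin{propB}
\leavevmode
\begin{enumerate}
\item For $(p_c)$ as in Theorem \ref{thm:main}, the parameters of quadratic cusps are dense in the bifurcation locus.
\item For $P\in\ncal$ and any $a\ne0$, the family $(\lcal_\sigma)$ has a quadratic cusp at which $b$ is well oriented.
\item If $a$ is well oriented at the cusp of $P\in\ncal$, there is $\epsilon>0$ such that all pairs close to $(P,a)$ have an $\epsilon$-target.
\end{enumerate}
\end{propB}

\subsection{Wandering domains}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parametrize an attracting petal of $g$ by an inverse Fatou coordinate $w(t)$, for $\re t$ large. Then $w(t)^k=A/t+O(|t|^{-1-\delta})$ with $A\neq0$ and $\delta=1/(2k)$. Thus
$$f_c(z,w(t))=p_{c+aA/t}(z)+O(|t|^{-1-\delta}).$$
At a quadratic cusp of period $q$, the map $F_c^q$ with time coordinate $t/q$ is therefore a slow perturbation of the model. Its velocity has the direction of $aA$.

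Let $V$ be an open set meeting the bifurcation locus. By Proposition B(1), (2) and Subsection \ref{sub:lav}, there is a quadratic cusp with parameter in $V$ at which $aA$ is well oriented. By B(3) its model has an $\epsilon$-target. By Lemma \ref{lem:trap} it traps a small closed ball $K$, whose $t$-radius we take less than $\epsilon/4$.

Call a quadratic cusp of period $q$ \emph{good} if $aA$ is well oriented there, it traps $K$, and its model has an $\epsilon'$-target with $q\epsilon'/4$ at least the $t$-radius of $K$. Our first cusp is good. Given a good cusp, Proposition A, applied to a forward image of $K$, yields infinitely many associated cusps which trap $K$. Their models and directions converge to a well oriented pair, so by B(3) they eventually have $\epsilon''$-targets with $\epsilon''$ independent of $m$. Their periods tend to infinity, so they are eventually good.

The points $x_m$ converge to a point of the parabolic basin of the old cycle. Hence the exact periods of the new cycles tend to infinity, and these cycles accumulate on every point of the old one.

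Choose $R_0$ such that, for the parameters and base points under consideration, all orbits meeting $\{|z|>R_0\}$ escape. Trapped orbits stay in $\{|z|\le R_0\}$. We can now choose inductively good cusps with parameters $c^{(j)}$ and exact periods $q_j\to\infty$, points $x^{(j)}$ on their cycles, times $n_j\to\infty$, and nested closed bidisks $V_j\subset\C\times V$ centered at $(x^{(j)},c^{(j)})$ and shrinking to a point, such that for $(x,c)\in V_j$:
\begin{itemize}
\item the first $n_j$ iterates of $K$ under $F_c$ lie in $\{|z|<R_0+1\}$;
\item $F_c^{n_j}(K)$ lies within distance $1/j$ of $(x,0)$;
\item $p_c^i(x)\ne x$ for $1\le i<q_j$.
\end{itemize}
Indeed, these open conditions hold at $(x^{(j)},c^{(j)})$ for a suitable large $n_j$.

Let $(x,c)$ be the common point of the $V_j$. Cusp parameters lie in the bifurcation locus, hence so does $c$. The orbit of $K$ under $F_c$ is bounded, so its interior lies in a Fatou component $U$, and $F_c^{n_j}\to(x,0)$ on $U$. Suppose that $F_c^i(U)$ and $F_c^{i+q}(U)$ lie in one component $U'$, with $q\ge1$. Then $F_c^{n_j-i}\to(x,0)$ on $U'$, so $F_c^{n_j+q}\to(x,0)$ on $U$. This forces $p_c^q(x)=x$, but $x$ is not periodic. Thus $U$ is wandering.
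\end{proof}

Theorem \ref{thm:quad} is a special case.

\begin{proof}[Proof of Theorem \ref{thm:space}]
Write $f=p(z)+w\,v(z)+O(w^2)$, where $\deg v<d$, and suppose that $p$ is in the bifurcation locus. After a small perturbation, $p$ has an indifferent cycle whose multiplier is different from $1$ and is not locally constant \cite[Theorem 4.2]{Mc1}. After a small perturbation of $v$, this multiplier is non-constant along $p_c=p+cv$, and $p+v$ has simple critical points none of which is ever mapped to a critical point. Then $c=0$ is a bifurcation parameter, and Theorem \ref{thm:main} applies to $f_c=f+cv$.

Now let $p$ be hyperbolic, which is an open condition. Let $(z_n,w_n)$ be an orbit in the Fatou set over the parabolic basin. The points $z_n$ cannot converge to the Julia set of $p$, because vertical derivatives along a tail of the orbit would then tend to infinity. So the orbit enters a set $D\times\pcal$, where $\pcal$ is a small petal of $g$ and $D$ is a small disk about an attracting periodic point of $p$ or about $\infty$. This connected set is mapped into itself by an iterate of $F$, and lies in a periodic Fatou component.
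\end{proof}

\begin{rem}
Every polynomial $g$ with a parabolic cycle is the base of a skew product with a wandering domain. Say $g^n$ is tangent to the identity at $0$, with $k$ petals. The multiplier of the cycle is a $k$-th root of unity, so Hermite interpolation gives a polynomial $\varphi$ with $\varphi(g^i(w))=w^k+O(w^{k+1})$ for all $i\ge0$. Theorem \ref{thm:main} applies to the $n$-th iterate of $(z^2+c+\varphi(w),g(w))$.
\end{rem}

\section{Estimates for near-parabolic maps}\label{sec:near}

We need parabolic implosion with error terms and with holomorphic dependence on $\alpha$ in a sector, so we include proofs. The coordinates are variants of those in \cite{Sh,Ou}. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ if also $B\lesssim A$.

Fix $f_0(z)=z+z^2+O(z^3)$. In this section $\alpha$ is small and $f$ is a holomorphic map with
$$f(0)=0,\qquad f'(0)=e^{2\pi i\alpha},\qquad|\arg\alpha|\le1/10,\qquad f-f_0=O(\alpha),$$
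the last estimate holding on compact subsets of the domain of $f_0$.

\subsection{Approximate Fatou coordinates}

Near $0$ write $f(z)-z=z(z-z_f)\phi(z)$, where $z_f=-2\pi i\alpha(1+O(\alpha))$. Let $\lambda_0,\lambda_1$ be the multipliers of $0,z_f$, and put $\kappa=1/\log\lambda_0+1/\log\lambda_1$. Expanding the logarithms gives $\kappa=\kappa_0+O(\alpha)$ for a constant $\kappa_0$. Define
$$u_f(z)=\frac1{2\pi i\alpha}\log\frac z{z-z_f}+\kappa\log(z-z_f)+\gamma_1z+\gamma_2z^2 .$$
The function $\Delta_f=u_f\circ f-u_f-1$ is holomorphic near $0$, since
$$\Delta_f=\frac{\Log(1+(z-z_f)\phi)}{\log\lambda_0}+\frac{\Log(1+z\phi)}{\log\lambda_1}-1+(f-z)\big(\gamma_1+\gamma_2(f+z)\big).$$
The sum of the first three terms vanishes at $0$ and $z_f$, so it equals $(f-z)D$ with $D$ holomorphic. On a fixed small circle, hence also inside it, $D$ is within $O(\alpha)$ of a function independent of $f$. Take $\gamma_1=-D(0)$ and $\gamma_2=(D(0)-D(z_f))/(2z_f)$. Then
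\begin{equation}\label{eq:Delta}
\Delta_f(z)=O(|z|^2|z-z_f|^2).
\end{equation}
Moreover $\Delta_f=\Delta_0+O(\alpha)$, and locally away from $0$ we have $u_f=u_0+O(\alpha)$. Here $u_0=-1/z+\kappa_0\log z+O(z)$ and $\Delta_0=u_0\circ f_0-u_0-1$.

Put $d(u)=\min(1,\dist(\alpha u,\Z))/|\alpha|$. For a large constant $H$ let
$$\Omega=\{u:\ d(u)>H,\ \im(\alpha u)>-\tfrac12\dist(\alpha u,\Z)\}.$$

\begin{lem}\label{lem:chart}
The function $u_f$ has an inverse $\vartheta_f$ on $\Omega$ which is $1/\alpha$-periodic, depends holomorphically on $f$, and satisfies
$$|\vartheta_f(u)|\asymp|e^{2\pi i\alpha u}|/d(u),\qquad|\vartheta_f'(u)|\asymp|e^{2\pi i\alpha u}|/d(u)^2.$$
In this chart $f$ lifts to
\begin{equation}\label{eq:lift}
\hat f(u)=u+1+O\big(|e^{2\pi i\alpha u}|\,d(u)^{-4}\big).
\end{equation}
As $\im(\alpha u)\to+\infty$ we have $\vartheta_f(u)\sim r_fe^{2\pi i\alpha u}$, where $\log r_f=(1-2\pi i\alpha\kappa)\log(-z_f)$.
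\end{lem}

\begin{proof}
Put $E=e^{2\pi i\alpha v}$ and $z(v)=-z_fE/(1-E)$. Then $z/(z-z_f)=E$, $z-z_f=-z_f/(1-E)$ and $z'(v)=(1+O(\alpha))z(z-z_f)$. For $\im(\alpha v)\ge-1$ we get $|z-z_f|\asymp1/d(v)$ and $|z|\asymp|E|/d(v)$. Off the rays $\alpha v\in\Z-i\R_+$,
$$u_f(z(v))=v+\kappa\big(\log(-z_f)-\Log(1-E)\big)+\gamma_1z+\gamma_2z^2.$$
Where $d(v)$ is large, this is $v+O(\log d(v))$, with derivative $1+O(1/d(v))$. For $u\in\Omega$ the disk $D(u,d(u)/2)$ avoids the rays. By Rouch\'e's theorem it contains a unique $v$ with $u_f(z(v))=u$. Set $\vartheta_f(u)=z(v)$. The assertions follow from these formulas and \eqref{eq:Delta}.
\end{proof}

As $\alpha\to0$, the maps $\vartheta_f$ converge to an inverse $\vartheta_0$ of $u_0$ on $\{|u|>H,\ \im u>-|u|/2\}$. We normalize the Fatou coordinates of $f_0$ by
$$\Phi(z)=\lim\big(u_0(f_0^n(z))-n\big),\qquad\Psi(X)=\lim f_0^n(\vartheta_0(X-n)).$$
They depend continuously on $f_0$. As $\im X\to+\infty$, summing \eqref{eq:lift} gives $\Phi(\vartheta_0(X))=X+o(1)$ and $\Psi(X)=\vartheta_0(X+o(1))$.

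\subsection{Convergence to the Lavaurs map}

Fix an integer $j$ with $1/5\le j|\alpha|\le1/3$, and put
$$\Phi_f(z)=u_f(f^j(z))-j,\qquad\Psi_f(X)=f^j(\vartheta_f(X-j)).$$
For fixed $j$ these maps depend holomorphically on $f$.

\begin{lem}\label{lem:lav}
The following estimates hold on compact subsets of the domains of the limit maps.
\begin{enumerate}
\item $\Phi_f-\Phi$ and $\Psi_f-\Psi$ are $O(|\log|\alpha||^{-3})$.
\item If $1/\alpha=m+\sigma$ with $\sigma$ bounded, then $f^m=\Psi_f(\Phi_f-\sigma)+O(m^{-3})$.
\item If moreover $|f_i-f|\le\eta=o(m^{-3})$ for $1\le i\le m$, then $f_m\circ\dots\circ f_1=f^m+O(m^3\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After a bounded number of iterations we may assume that $z=\vartheta_f(u)$, with $u$ bounded, $|u|>2H$ and $|\arg u|<1/10$. By \eqref{eq:lift}, for $i\le j$ the point $\hat f^i(u)$ stays in $\Omega$, within distance $1$ of $u+i$. So in
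$$\Phi_f(z)=u_f(z)+\sum_{i<j}\Delta_f(f^i(z))$$
the $i$-th term is $O((i+1)^{-4})$, as it is in the corresponding series for $\Phi$. The terms with $i>\frac12|\log|\alpha||$ contribute $O(|\log|\alpha||^{-3})$. The remaining terms of the two series differ by $O(2^i|\alpha|)$, which sums to $O(|\alpha|^{1/2})$. The same argument for $f^{-1}$ applies to $\Psi_f^{-1}=u_f\circ f^{-j}+j$ in the outgoing petal, and gives the estimate for $\Psi_f$.

(2) We have $f^j(z)=\vartheta_f(\Phi_f(z)+j)$, and $d\asymp m$ during the next $m-2j$ steps. By \eqref{eq:lift} and periodicity, $f^{m-j}(z)=\vartheta_f(\Phi_f(z)-\sigma-j+O(m^{-3}))$. Now apply $f^j$.

(3) Except for boundedly many steps at each end, the orbit lies in a part of the chart where $|\vartheta_f'|\gtrsim m^{-2}$. There $f_i$ lifts to $\hat f+O(m^2\eta)$. The products of the derivatives $\hat f'=1+O(d^{-4})$ along the orbit are bounded, so the errors add up to $O(m^3\eta)$.
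\end{proof}

\begin{lem}\label{lem:koenigs}
Suppose that $1/\alpha-m\to\sigma$ with $\im\sigma>0$. Let $\psi_f$ be the Koenigs parametrization at $0$, so that $\psi_f'(0)=1$ and $f(\psi_f(\xi))=\psi_f(\lambda_0\xi)$. For a large constant $y_0$, the map $\psi_f$ is univalent on $\{|\xi|<|r_f|e^{-2\pi|\alpha|y_0}\}$, with values $O(1/y_0)$, and
$$\psi_f(r_fe^{2\pi i\alpha X})\to\chi_\sigma(X)\quad\text{locally uniformly on }\{\im X>y_0\}.$$
The limit depends only on $(f_0,\sigma)$, continuously. It is non-constant and satisfies \eqref{eq:chi}.
\end{lem}

\begin{proof}
Let $y=\im(\alpha X)/|\alpha|\ge y_0$. The distance from $k/\alpha$ to the half-line $X-\R_+$ is at least $y$, and at least $|\im X-k\im(1/\alpha)|$. Summing over $n\ge0$ and then over $k\in\Z$ gives $\sum|X-n-k/\alpha|^{-4}\lesssim y^{-2}$. Also $\sum_n|e^{2\pi i\alpha(X-n)}|\lesssim m^2$. So the errors in \eqref{eq:lift} along $X-n$ sum to $O(y^{-2}+m^{-2})$, and
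$$\psi_f(r_fe^{2\pi i\alpha X})=\lim_nf^n(\vartheta_f(X-n))=\vartheta_f\big(X+O(y^{-2}+m^{-2})\big).$$
These values lie in a disk where $f$ is injective, which gives univalence.

Any limit $\chi$ satisfies $\chi(X)=\vartheta_0(X+O((\im X)^{-2}))$. It also satisfies \eqref{eq:chi}, by Lemma \ref{lem:lav} and the identity $\lambda_0^m=e^{-2\pi i\alpha(1/\alpha-m)}$. Hence $Y=\Phi\circ\chi$ commutes with $X\mapsto X+1$, we have $Y(X)-X\to0$ as $\im X\to+\infty$, and
$$Y(X-\sigma)=\Phi\circ\Psi(Y(X)-\sigma).$$
In the coordinate $e^{2\pi iX}$, this says that $Y$ is the Koenigs parametrization of a repelling germ of multiplier $e^{-2\pi i\sigma}$. So $Y$ is unique and depends continuously on $(f_0,\sigma)$. The same holds for $\chi(X)=\Psi(Y(X+\sigma)-\sigma)$.
\end{proof}

\section{Slow passage near a cusp}\label{sec:slow}

We work in the setting of Proposition A, in normalized coordinates, so that $-a=|a|e^{-i\beta}$. We will construct an invariant curve of $G_c$, and show that all orbits from $K$ deviate from it in the same way.

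\subsection{Notation}

Let $M$ be a large integer, and let $\alpha$ range over the complex window
$$|1/\alpha-M|<\beta^2M.$$
Put
$$c=c(\alpha),\qquad h=\pi\alpha,\qquad t_0=-a/h^2,\qquad N=|a|M^2/\pi^2,\qquad\ell=M^{4/3}.$$
Thus $t_0=Ne^{-i\beta}(1+O(\beta^2))$. All estimates are uniform in $\alpha$, and $o(1)$ refers to $M\to\infty$. The constants in $O(\beta)$ and $O(\beta^2)$ are absolute. The letter $\eta$ denotes positive constants independent of $M$, which may change from line to line.

For $|t|>N/10$ and $|\arg t|<\pi/3$ write, near $z=0$,
\begin{equation}\label{eq:weier}
P_{c,t}(z)-z=\big((z-\zeta_0(t))^2-Q(t)\big)\,\phi(z,t).
\end{equation}
By \eqref{eq:normal} and Cauchy's estimates, $\zeta_0=O(M^{-2})$, $\phi=1+O(|z|+M^{-2})$, and the $t$-derivatives of both are $O(|t|^{-2})$. Also
$$Q(\infty)=-h^2(1+O(1/M)),\qquad Q'(t)=at^{-2}(1+O(M^{-\delta})).$$
So $Q$ is nearly affine in $1/t$, and has a single zero $t_*=t_0(1+o(1))$, the \emph{turning point}. Off the half-line $t_*-\R_+$ take the branch
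$$s(t)=\sqrt{Q(t)}=ih\,\frac{\sqrt{t-t_*}}{\sqrt t}\,(1+o(1)).$$
Then $\zeta=\zeta_0+s$ is a fixed point of $P_{c,t}$. Its multiplier is $\lambda=1+2s\,\phi(\zeta,t)$, and $\lambda(\infty)=e^{2ih}$. With $\rho(t)=|t|^{-2}|s(t)|^{-1}$ we have
\begin{equation}\label{eq:adiab}
|s'|\asymp\rho,\qquad|\zeta'|\lesssim\rho,\qquad\text{and}\qquad\rho\lesssim R^{-3/2}|s|^2\ \text{ if }|t-t_*|\ge R\ell.
\end{equation}
The constants here are independent of $R$, which will be a large fixed number.

\subsection{An invariant curve}

Let $t_1=t_*+R\ell$ and $S=t_1+\{|\arg\tau|<\pi/4\}$. For $t\in S$ and $|\arg\tau|\le\pi/4$ we have
\begin{equation}\label{eq:mono}
|s(t+\tau)|\gtrsim|s(t)|,\qquad\rho(t+\tau)\lesssim\rho(t),\qquad\re\big(e^{-i\pi/4}s(t)\big)\ge|s(t)|/3.
\end{equation}
The first two hold because $|t|\asymp N+|t-t_*|$ on $S$. The third holds because $\arg t$ lies between $\arg t_*$ and $\arg(t-t_*)$, so that $|\arg s-\pi/2|\le\pi/8+O(\beta)$.

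For $G$ bounded and holomorphic on $S$, define
$$\acal G(t)=G(t)-\int_0^{1/2}G(t+x)\,dx+\sum_\pm\int_{\frac12+e^{\pm i\pi/4}\R_+}\frac{G(t+\tau)}{e^{\mp2\pi i\tau}-1}\,d\tau.$$
If $G$ decays exponentially, the residue theorem applied to $G(t+\tau)\cot\pi\tau$ gives the Abel--Plana formula $\sum_{n\ge0}G(t+n)=\int_0^\infty G(t+x)\,dx+\acal G(t)$. Applying it to $e^{-\varepsilon t}G$ and letting $\varepsilon\to0$, we obtain for every bounded $G$:
\begin{equation}\label{eq:AP}
v'=G,\quad y=v-\acal G\qquad\Longrightarrow\qquad y(t+1)-y(t)=G(t).
\end{equation}

\begin{lem}\label{lem:curve}
If $R$ and then $M$ are large, there is a holomorphic function $Z$ on $S$, depending holomorphically on $\alpha$, with
$$Z(t+1)=P_{c,t}(Z(t)),\qquad|Z-\zeta|\lesssim\rho/|s|.$$
\end{lem}

\begin{proof}
Use the norm $\|G\|=\sup_S|G|/\rho$. By \eqref{eq:mono}, $\acal$ is bounded for this norm. Let $A=\lambda-1=2s(1+o(1))$. The equation $v'-Av=G$ has the solution
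$$JG(t)=-\int_{t+e^{-i\pi/4}\R_+}\exp\Big(-\int_t^\tau A\Big)G(\tau)\,d\tau.$$
By \eqref{eq:mono}, $|JG|\lesssim\|G\|\rho/|s|$, and therefore $\|(JG)'\|\lesssim\|G\|$. Since $A=O(1/M)$, for any $\varphi$ of finite norm we can solve
$$G=\varphi-A\cdot\acal\big((JG)'\big)$$
by a Neumann series. By \eqref{eq:AP}, the function $y_\varphi=JG-\acal((JG)')$ satisfies
$$y_\varphi(t+1)-\lambda y_\varphi(t)=\varphi(t),\qquad|y_\varphi|\lesssim\|\varphi\|\rho/|s|,$$
with constants independent of $R$. The graph of $Z=\zeta+y_\varphi$ is invariant exactly when
$$\varphi=\zeta(t)-\zeta(t+1)+\big(P_{c,t}(\zeta+y_\varphi)-\zeta-\lambda y_\varphi\big).$$
The difference $\zeta(t)-\zeta(t+1)$ has bounded norm, and the bracket is quadratic in $y_\varphi$. By \eqref{eq:adiab}, the right side is a contraction of a fixed ball, with constant $O(R^{-3/2})$. Every step is holomorphic in $\alpha$.
\end{proof}

Let $\Lambda(t)=P_{c,t}'(Z(t))$ and $\Theta(t)=\int_{t_1}^t\log\Lambda-\acal(\log\Lambda)(t)$. By \eqref{eq:AP},
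$$e^{\Theta(t+1)}=\Lambda(t)e^{\Theta(t)}.$$

\begin{lem}\label{lem:theta}
For $t\in S$ with $\re t\ge2N$,
\begin{equation}\label{eq:Lambda}
\log\Lambda(t)=2ih\sqrt{1-t_0/t}+O(M^{1-\delta}/|t|).
\end{equation}
There is an absolute constant $C_0$ such that, for $|t|\asymp M^3\log M$ and $|\arg t|\le\pi/8$,
\begin{equation}\label{eq:Theta}
\Theta(t)=2ih\Big(t-\frac{t_0}2\log\frac t{t_0}+C_0t_0\Big)+o(M).
\end{equation}
\end{lem}

\begin{proof}
For $\re t\ge2N$,
$$(\log\lambda)'=2s'(1+O(1/M))=\big(2ih\sqrt{1-t_0/t}\big)'+O(M^{1-\delta}/|t|^2).$$
Integrate from $+\infty$ and use $\Lambda-\lambda=O(M^2/|t|^2)$ to get \eqref{eq:Lambda}.

On the segment $[t_1,2N]$ we have $\log\Lambda=2s(1+o(1))+O(1/|t-t_*|)$. Together with \eqref{eq:Lambda} this gives $\Theta(t)=2ih\int_{t_0}^t\sqrt{1-t_0/\tau}\,d\tau+o(M)$. Finally, $\int_1^x\sqrt{1-1/y}\,dy=x-\frac12\log x+C_0+O(1/x)$.
\end{proof}

\subsection{The Stokes constant}

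We write orbits of $G_c$ as $(z_t,t)$, where $t$ increases in steps of $1$.

\begin{prop}\label{prop:stokes}
There is a holomorphic function $\Pi(\alpha)$ on the window, with $|\Pi|\asymp1/\ell$, such that every orbit starting in $K$ satisfies, for $2N+2\le\re t\le2N+3$,
$$z_t-Z(t)=\Pi\,e^{\Theta(t)}\big(1+O(e^{-\eta M})\big)=O(e^{-\eta M}).$$
\end{prop}

The essential point is that $\Pi$ does not depend on the orbit, nor even on $t$ modulo $1$.

\begin{proof}
{\bf Step 1: an attracting tube.} Consider the box
$$N/4\le\re t\le3N,\qquad R\ell\le\im(t-t_*)\le3\beta N.$$
The real axis crosses it at height $\beta N(1+O(\beta))$ above $t_*$. The angle $\theta=\arg(t-t_*)-\arg t$ satisfies
$$\sin\theta=\frac{|t_*|}{|t|}\sin\big(\arg(t-t_*)-\arg t_*\big),$$
so $\beta/4\le\theta\le\pi+O(\beta)$ in the box. Hence $\re s\le-\beta|s|/10$ there. Moreover $|s|\ge|h|/2$ if $\re t\le3N/4$ or $\re t\ge3N/2$, and in the first case $\arg(-s)=O(\beta)$.

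Call $\{|z-\zeta(t)|\le\beta|s(t)|/50\}$, with $t$ in the box, the \emph{tube}. In it $P_{c,t}'(z)=1+2s+2(z-\zeta)+o(s)$, so
\begin{equation}\label{eq:tube}
|P_{c,t}'(z)|\le1+\re s(t).
\end{equation}
In one step the center and radius of the tube change by $O(R^{-3/2}|s|^2)$. So for $R$ large, orbits cannot leave the tube while $t$ is in the box. The same holds for the tube of half the radius, and the tube contains the graph of $Z$ over the part of $S$ in the box. We now fix $R$.

Put $\mu=|h|N\asymp M$. By \eqref{eq:tube}, two orbits with the same $t$-coordinates which are in the tube from $\re t=N/2$ on are $O(e^{-\mu/10})$ apart from $\re t=3N/4$ on.

\smallskip
{\bf Step 2: orbits from $K$ enter the tube.} Since $K$ is trapped at $c=0$, a fixed high iterate of $K$ has $z$-projection in $\pcal_r$ for all large $M$. From then until $\re t=N/2$, the number $\gamma=c+a/t$ satisfies $|\gamma|\ge|a|/(3|t|)$ and $\arg(-\gamma)=O(\beta)$. So $z_t$ stays in $\pcal_r$ by Lemma \ref{lem:trap}.

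Compare it with the orbit $\tilde z_t$ which starts on the graph of $\zeta$ when $t$ enters the box. The difference quotient of $P_{c,t}$ between the two is
$$1+z_t+\tilde z_t+O(|z_t|^2+|\tilde z_t|^2+M^{-2}),$$
of modulus at most $1-|\tilde z_t|/2$. Thus $z_t-\tilde z_t=O(e^{-\eta M})$ when $\re t$ reaches $N/2$, and $z_t$ is then in the tube.

\smallskip
{\bf Step 3: deviation from $Z$.} An orbit in the tube enters $S$ at a time $t_e$ with $|t_e-t_1|\le5\beta N$. On $[t_1,t_e]$ we have $|\log\Lambda|\le3|s|\le9\sqrt\beta\,|h|$. Hence, for $\beta_0$ small enough,
$$|\Theta(t_e)|\le50\beta^{3/2}\mu\le\beta\mu/100.$$
Put $y_t=z_t-Z(t)$ from time $t_e$ on. By \eqref{eq:tube} and \eqref{eq:mono}, $\sum|y_t|=O(1)$ within the box, and $|y_t|\le e^{-\beta\mu/50}$ for $\re t\ge2N$. Since
\begin{equation}\label{eq:dev}
y_{t+1}=\Lambda(t)\,y_t\,(1+O(y_t)),
\end{equation}
the quantity $y_te^{-\Theta(t)}$ changes only by a factor bounded above and below. In particular it is $O(e^{\beta\mu/100})$. The difference of two orbits satisfies the analogue of \eqref{eq:dev}. So for two orbits as at the end of Step 1,
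\begin{equation}\label{eq:two}
(z_t-\tilde z_t)\,e^{-\Theta(t)}=O(e^{\beta\mu/100-\mu/10}).
\end{equation}

For $t$ in the box with $2N\le\re t\le2N+6$, let $z(t)$ be the value at time $t$ of the orbit starting on the graph of $\zeta$ at time $t-\lfloor8N/5\rfloor$. The function
$$\Pi_1(t)=(z(t)-Z(t))\,e^{-\Theta(t)}$$
is holomorphic in $(\alpha,t)$. By \eqref{eq:dev} and \eqref{eq:two},
$$\Pi_1=O(e^{\beta\mu/100}),\qquad\Pi_1(t+1)-\Pi_1(t)=O(e^{-\beta\mu/100}).$$

\smallskip
{\bf Step 4: $\Pi_1$ is almost constant.} Let $t,t'$ have real parts in $[2N+2,2N+3]$, at most $1/2$ apart, and lie at distance at least $\ell$ from the top and bottom of the box. Take a rectangle of width $1$ and full height, with $t,t'$ inside at distance at least $1/4$ from its vertical sides. Integrating over its boundary,
$$\Pi_1(t)-\Pi_1(t')=\frac1{2i}\oint\Pi_1(\tau)\big(\cot\pi(\tau-t)-\cot\pi(\tau-t')\big)\,d\tau.$$
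The vertical sides cancel up to $O(Ne^{-\beta\mu/100})$. On the horizontal sides the kernel is $O(e^{-2\pi\ell})$, and $\ell/\mu\to\infty$. Therefore $\Pi_1(t)=\Pi+O(e^{-\eta M})$ for all such $t$, where $\Pi:=\Pi_1(2N+5/2)$. By Step 2 and \eqref{eq:two}, it remains to prove that $|\Pi|\asymp1/\ell$.

\smallskip
{\bf Step 5: the size of $\Pi$.} Take one of the orbits defining $\Pi_1$ on the line $\im(t-t_*)=(R+1)\ell$. Let $t'$ be a time on it with $\re(t'-t_*)=(3R+3)\ell+O(1)$. Then $t'\in S$ and $\Theta(t')=O(1)$, so $|\Pi_1|\asymp|y_{t'}|\lesssim1/\ell$ for this orbit.

Suppose that $\ell y_{t'}\to0$ along a sequence of $M$ and $\alpha$. Pass to a subsequence with $\ell^3h^2/t_*\to\nu$. Then $\nu\ne0$ and $\arg\nu=O(\beta)$. In the variables $Y=\ell z$ and $x=(t-t_*)/\ell$, equation \eqref{eq:weier} reads, on bounded sets,
$$Y(x+1/\ell)-Y(x)=\big(Y(x)^2+\nu x+o(1)\big)/\ell.$$
By the Arzel\`a--Ascoli and Montel theorems we obtain two limiting solutions of $Y'=Y^2+\nu x$. The orbit gives a solution on the line $\im x=R+1$, with $\re Y<0$ because of the tube. The curve $Z$ gives a holomorphic solution on the sector $|\arg(x-R)|<\pi/4$. They agree at one point, so both equal $-U'/U$ for a single nonzero solution of $U''+\nu xU=0$.

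Since $\re Y<0$, the function $U$ is bounded as $\re x\to-\infty$ along the line. It is therefore a multiple of the Airy function $\operatorname{Ai}(-\nu^{1/3}x)$. But $\operatorname{Ai}$ has arbitrarily large negative zeros, so $-U'/U$ has poles in the sector. This is a contradiction.
\end{proof}

\section{Proof of Proposition A}\label{sec:A}

We keep the notation of Section \ref{sec:slow}. Define the recentered maps
$$f_t(y)=P_{c,t}(Z(t)+y)-Z(t+1).$$
For $|t|\asymp M^3\log M$ and $|\arg t|\le\pi/8$ they satisfy the hypotheses of Section \ref{sec:near}, with multiplier $\Lambda(t)$. Let $r(t)=r_{f_t}$ and define the \emph{phase}
$$\Xi(\alpha,t)=\frac{\Theta(t)+\log\Pi-\log r(t)}{2\pi i\alpha}.$$
It is holomorphic in $(\alpha,t)$. On a slightly smaller window we may choose $\log\Pi=O(\log M)$, and $\log r(t)=O(\log M)$ as well. Since $t_0=2b/\alpha^2$, equation \eqref{eq:Theta} gives, for a constant $C_1$,
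\begin{equation}\label{eq:Xi}
t-\Xi(\alpha,t)=b\alpha^{-2}\big(\log(\alpha^2t)+C_1+o(1)\big).
\end{equation}

\subsection{Choice of the cusp}

\begin{lem}\label{lem:choice}
For arbitrarily large $M$ there are integers $m,k$ and a time $T\in W_0+\Z$, with $|m-M|<\beta^2M/4$ and $\re T\asymp M^3\log M$, such that
$$|\Xi(\alpha_m,T)-k/\alpha_m-X_0|<\epsilon/2.$$
\end{lem}

\begin{proof}
{\bf Step 1: interpolation in $m$.} Let $f$ be $P_{c(\alpha)}$, conjugated by a translation so that its fixed point of multiplier $e^{2\pi i\alpha}$ is $0$. Take $j=\lfloor M/4\rfloor$ in Lemma \ref{lem:lav}. By part (1) of that lemma, the family $\sigma\mapsto\Psi_f(\Phi_f-\sigma)$ has a cusp of period $q$ at a parameter $\sigma_*+O((\log M)^{-3})$, holomorphic in $\alpha$. For complex $m$ with $|m-M|<\beta^2M/2$, let $\alpha(m)$ be the value of $\alpha$ for which this parameter equals $1/\alpha-m$. It exists and is holomorphic by Rouch\'e's theorem, and
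$$\sigma(m):=1/\alpha(m)-m=\sigma_*+O((\log M)^{-3}).$$
For integer $m$, Lemma \ref{lem:lav}(2) and the transversality of the cusp equations give
\begin{equation}\label{eq:interp}
1/\alpha_m=1/\alpha(m)+O(M^{-3}).
\end{equation}

\smallskip
{\bf Step 2: reduction to a sequence on the torus.} Put $E(m,t)=t-\Xi(\alpha(m),t)$. By \eqref{eq:Xi} and Cauchy's estimates, $\partial_tE=O(1/(M\log M))$. Let $k_0=-\im b/\im\sigma_*$. This is positive, because $\arg b=-\beta$. For complex $k$ with $|k/(m^2\log M)-k_0|<k_0/10$, the contraction principle gives a unique solution $\tau=\tau(m,k)$ of
$$\tau=k\sigma(m)+E(m,km+\tau),\qquad|\tau|\le M^{5/2}.$$
It is holomorphic. Since $k(\sigma(m)-\sigma_*)=o(M^2)$, it satisfies
$$\tau(m,k)=k\sigma_*+bm^2\big(\log(k/m)+C_1+o(1)\big),\qquad\partial_k\tau=\sigma_*+o(1).$$
In particular
$$\frac{\tau(m,k)-\overline{\tau(\bar m,\bar k)}}{2i\,m^2\log M}=\im\sigma_*\cdot\Big(\frac k{m^2\log M}-k_0\Big)+o(1).$$
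By Rouch\'e's theorem this function has a unique zero $k(m)=(k_0+o(1))m^2\log M$, holomorphic in $m$. For real $m$, both $k(m)$ and $\tau(m,k(m))$ are real. Put
$$\Gamma(m)=\tau(m,k(m))-k(m)\sigma_*=m^2\big(b\log m+C_M+o(1)\big),$$
where $C_M$ depends only on $M$. By Cauchy's estimates,
\begin{equation}\label{eq:third}
\Gamma'''(m)=(2b+o(1))/m\qquad\text{for }|m-M|<\beta^2M/4.
\end{equation}

\smallskip
{\bf Step 3: equidistribution.} We use van der Corput's estimate \cite[Theorem 5.11]{Ti}: if $\varphi$ is real and $|\varphi'''|\asymp\varepsilon$ on an interval of length $L\ge1$, then the sum of $e^{2\pi i\varphi(m)}$ over its integers is $O(L\varepsilon^{1/6}+L^{1/2}\varepsilon^{-1/6})$.

Consider the uniform distribution on the points $\Gamma(m)\in\C/(\Z+\sigma_*\Z)$, for the integers $m$ in \eqref{eq:third}, and take a weak limit as $M\to\infty$. A character of the torus has the form $e^{2\pi il}$ with $l$ real linear. If $l(b)\ne0$, the estimate applies to $l\circ\Gamma$ with $\varepsilon=1/M$, and the character sum is $O(M^{5/6})$. So these Fourier coefficients of the limit measure vanish. The measure is thus invariant under translation by $\R b$, and its support contains a line of direction $b$.

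By (T3), for arbitrarily large $M$ there are integers $m,k,k'$ such that
$$|\Gamma(m)+k\sigma_*+X_0-W_0-k'|<\epsilon/4.$$
Since $\im(\Gamma(m)+k\sigma_*)=(k-k(m))\im\sigma_*$, we have $k-k(m)=O(1)$. Hence $\tau(m,k)=\Gamma(m)+k\sigma_*+o(1)$. Put $T=W_0+km+k'$. Then $T=km+\tau(m,k)+X$ with $|X-X_0|\le\epsilon/4+o(1)$, and
$$\Xi(\alpha(m),T)-k/\alpha(m)=T-E(m,T)-km-k\sigma(m)=X+o(1).$$
The derivative of the left side with respect to $1/\alpha$ is $O(M^2\log M)$. So by \eqref{eq:interp} we may replace $\alpha(m)$ with $\alpha_m$.
\end{proof}

\subsection{Release}

From now on $m,k,T$ are given by Lemma \ref{lem:choice}, $\alpha=\alpha_m$ and $X=\Xi(\alpha,T)-k/\alpha$. We assume, as we may, that $\im X_0>y_0+2$.

\begin{lem}\label{lem:release}
Let $(z,W)\in K$ and $T'=T+W-W_0$. Uniformly on $K$,
$$z_{T'}=\chi_{\sigma_*}(X+W-W_0)+o(1).$$
\end{lem}

\begin{proof}
Write $\Lambda(T)=e^{2\pi i\alpha'}$. By \eqref{eq:Lambda}, $1/\alpha'-1/\alpha=O(M^3/|T|)\to0$, so Lemma \ref{lem:koenigs} applies to $f_T$ with limit $\sigma_*$. Let $\psi=\psi_{f_T}$, which is univalent on the disk of radius $\varrho=|r(T)|e^{-2\pi|\alpha'|y_0}$. Put $y_t=z_t-Z(t)$ and $\xi^0_t=\Pi e^{\Theta(t)}$. By the definition of $\Xi$,
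\begin{equation}\label{eq:end}
\xi^0_{T'}=r(T)\exp\big(2\pi i\alpha'(X+W-W_0+o(1))\big).
\end{equation}
As $Z=O(1/M)$, it suffices to prove that $y_{T'}=\psi(\xi^0_{T'}e^{o(1/M)})$.

\smallskip
{\bf Step 1: the delay.} Along the orbit $\im t$ is bounded. For $\re t\ge2N$ the number
$$2ih\big(\sqrt{1-t_0/t}-1\big)=\frac{-2ih\,t_0/t}{1+\sqrt{1-t_0/t}}$$
has modulus $\asymp M/|t|$ and argument in $[-\pi/2-3\beta,-\pi/2-\beta/2]$. Also $\re(2ih)\asymp M^{-2}$, because $\im\sigma_*>0$. By \eqref{eq:Lambda},
$$\re\log\Lambda(t)=\re(2ih)-\theta(t)M/|t|,\qquad\theta(t)\asymp1.$$
So $|\xi^0_t|$ decreases until time $\eta M^3$, by a total factor at most $e^{-\eta M\log M}$. It gains at most a factor $e^{O(M)}$ until time $CM^3$, for a large constant $C$. After that it increases at a rate $\asymp M^{-2}$. By \eqref{eq:end},
\begin{equation}\label{eq:back}
|\xi^0_{T'-n}|\le\varrho\,e^{-\eta/M-\eta n/M^2}\qquad\text{as long as }\re T'-n\ge CM^3.
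\end{equation}
Hence $\xi^0_t=O(e^{-\eta M})$ for $2N+2\le\re t\le\frac12\re T$. Proposition \ref{prop:stokes} and induction on \eqref{eq:dev} give $y_t=\xi_t^0(1+O(e^{-\eta M}))$ in this range. At its end, $\xi_t=\psi^{-1}(y_t)$ satisfies the same estimate, since $\log\varrho=O(\log M)$.

\smallskip
{\bf Step 2: the escape.} For the remaining times $t=T'-n$ we prove by induction that $\xi_t$ is defined and $\log(\xi_t/\xi^0_t)=o(1/M)$. We have $\partial_tf_t=O(|Z'|+|t|^{-2})=O(M/|T|^2)$. With $\gamma=(n+1)M/|T|^2$, this gives
$$y_{t+1}=\psi(\Lambda(T)\xi_t)\,e^{\omega},\qquad\omega=\log\frac{f_t(y_t)}{f_T(y_t)}=\log\frac{\Lambda(t)}{\Lambda(T)}+O(\gamma|y_t|)=O(\gamma).$$
Put $x=|\Lambda(T)\xi_t|/\varrho$. By \eqref{eq:back} and the induction hypothesis, $x\le e^{-\eta/M-\eta n/M^2}$ with a smaller $\eta$. In particular $\gamma=o((1-x)^2)$.

By the Schwarz lemma $|y_t|\lesssim x$. By Koebe's distortion theorem, $\psi(\xi)/(\xi\psi'(\xi))=1+O(x/(1-x))$ at $\xi=\Lambda(T)\xi_t$, and also within relative distance $(1-x)/2$ of this point. We can therefore lift the multiplication by $e^\omega$ through $\psi$, and obtain
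$$\log\frac{\xi_{t+1}}{\xi_t}=\log\Lambda(t)+O\Big(\frac{\gamma x}{1-x}\Big).$$
The sum of these errors is at most a constant times
$$\frac M{|T|^2}\sum_{n\ge0}\frac{n+1}{e^{\eta(n+1)/M^2}-1}\lesssim\frac{M^5}{|T|^2}\lesssim\frac1{M(\log M)^2}.$$
This closes the induction.
\end{proof}

\subsection{Capture}

Consider times $t$ from $T'$ on. For $0\le i\le mq$, the map $P_{c_m,t+i}$ differs from $P_{c_m+a/t}$ by
$$O(M|t|^{-2}+|t|^{-1-\delta})=o(1/|t|).$$
As $1/t=o(M^{-3})$, we have $c_m+a/t=c(\alpha'')$ with $1/\alpha''-m\to\sigma_*$. By Lemma \ref{lem:lav}, any $m$ consecutive fiber maps compose to $\lcal_{\sigma_*}+o(1)$, uniformly in $t$. A single fiber map is $f_0+o(1)$.

Use normalized coordinates at $(x_m,c_m)$. The $z$-coordinates converge to the one at $(x_*,\sigma_*)$, and \eqref{eq:normal} holds with uniform constants. Fix a small $r$. Since $|X+W-W_0-X_0|<3\epsilon/4$, Lemma \ref{lem:release} and (T2) show that a further iterate of $K$ has $z$-projection in $\pcal_r$, provided $M$ is large.

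In the new coordinates $a$ becomes a well oriented vector $a_m$, with $|a_m|\asymp M^3$. Put $\gamma=a_m/t$, which is $o(1)$ uniformly in $t$. By Lemma \ref{lem:lav}(3), on $\pcal_r$ the composition of $mq$ consecutive fiber maps is
$$P^{mq}_{c_m}(z)+\gamma\,\big(1+O(r)+o(1)\big).$$
By Lemma \ref{lem:trap}, $K$ is trapped by $(x_m,c_m)$. This proves Proposition A. \qed

\section{Proof of Proposition B}\label{sec:B}

\subsection{A first cusp}

Part (1) is a version of McMullen's universality theorem \cite{Mc2}, whose argument we follow. The hypothesis on critical points holds for all but countably many $c$, and the bifurcation locus is perfect. So we may start at a bifurcation parameter $c_0$ where it holds. Near $c_0$ the critical points move holomorphically, and for at least one of them the iterates do not form a normal family of functions of $c$ \cite[Theorem 4.2]{Mc1}.

Choose a repelling cycle of period $q\ge3$ on which no critical point lands persistently. Let $\rho(c)$ be its multiplier and $\psi_c:\C\to\C$ a Koenigs parametrization. At $c_0$ no critical point is postcritical. Hence, for $c$ near $c_0$, each critical point has the form $\psi_c(x(c))$ with $x(c)\ne0$ and $\psi_c'(x(c))\ne0$.

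By Montel's theorem, a critical point lands on the cycle at some $c_1$ arbitrarily close to $c_0$. Let $\omega(c)=\psi_c(x(c))$ be the continuation of the last critical point on this orbit. For a suitable $j$,
$$p_c^{j+nq}(z)=\psi_c\Big(\rho(c)^n\big(v(c)+A(c)(z-\omega(c))^2+O((z-\omega(c))^3)\big)\Big),$$
where $v(c_1)=0$, $v\not\equiv0$ and $A(c_1)\ne0$. By Rouch\'e's theorem, $\rho^nv-x$ has a zero $c_n$ exponentially close to $c_1$. Its derivative $D_n$ there satisfies $|D_n|\asymp1/|c_n-c_1|$. Let $C_n=\psi_{c_n}'(x(c_n))$ and $B_n=C_nA(c_n)\rho(c_n)^n$. In the coordinates
$$z=\omega(c_n)+\frac{z'}{B_n},\qquad c=c_n+\frac{c'}{B_nC_nD_n},$$
the family $p_c^{j+nq}$ converges locally uniformly to $z'^2+c'$. This proves (1).

\subsection{Well oriented cusps of the Lavaurs family}

The cycles of period $3$ of $z^2+1/4$ have multipliers $9\pm2\sqrt2\,i$. Their quotient is not a root of unity, since the only roots of unity in $\mathbb Q(\sqrt{-2})$ are $\pm1$. We choose $\ncal$ so small that the following hold for $P\in\ncal$. Each $P_c$ is quadratic-like over $D(0,3)$. Moreover $f_0$ has a repelling point $x$ of period $3$, of multiplier $\rho$, such that every arc of length $\beta_0/2$ contains $\arg\rho^{2n}$ for infinitely many $n$.

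By the straightening theorem \cite{DH}, $f_0$ is hybrid equivalent to $z^2+1/4$. So the interior of its filled Julia set $\mathcal K$ is the parabolic basin $\bcal$, which contains the critical point $\omega$. Also, every open set meeting $\partial\mathcal K$ has an iterate which covers $\mathcal K$.

It follows that $\Psi$ takes the value $x$, and that preimages of $\omega$ accumulate at $x$. Neither $x$ nor $\omega$ is postcritical. Pull back a small disk about $\omega$ to a neighborhood of $x$, then $n$ times by the local inverse of $f_0^3$, then by a local inverse of $\Psi$. We obtain inverse branches of $\Psi$ on a fixed disk, sending $\omega$ to points $X_n$ with $D_n:=\Psi'(X_n)\sim C\rho^n$, $C\ne0$. By Koebe's theorem, $\Psi(X_n+y/D_n)=\omega+y+O(y^2)$ uniformly in $n$.

The critical orbit does not return to $\omega$, so $A=\Phi''(\omega)/2\ne0$. In the coordinates
$$z=\omega+\frac{z'}{AD_n},\qquad\sigma=\Phi(\omega)-X_n-\frac{c'}{AD_n^2},$$
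the family $\lcal_\sigma$ converges to $z'^2+c'$. The vector $b$ becomes $-AD_n^2b$, which is well oriented for infinitely many $n$. This proves (2).

\subsection{Construction of a target}

Let $a$ be well oriented, and let $(x_1,\sigma_1)$ be a cusp as just constructed.

\begin{lem}
We have $\im\sigma_1>0$.
\end{lem}

\begin{proof}
The parameters $\sigma$ for which $\lcal_\sigma$ has an attracting fixed point near $x_1$ contain a small sector at $\sigma_1$ of opening greater than $\pi$. If $\im\sigma_1\le0$, one of them has $\im\sigma<0$. Take $\alpha=1/(m+\sigma)$ with $m$ large. Then $P_{c(\alpha)}$ has an attracting fixed point near $0$, and another attracting cycle passing near $x_1$. This is impossible for a quadratic-like map.
\end{proof}

\begin{lem}\label{lem:access}
Let $D\subset\bcal$ be an open disk. There are $X_0$, $\epsilon>0$ and a finite composition of $f_0$ and $\lcal_\sigma$ which sends $\chi_\sigma(\overline D(X_0,\epsilon))$ into $D$ for all $\sigma$ near $\sigma_1$.
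\end{lem}

\begin{proof}
Extend $\chi=\chi_{\sigma_1}$ by $\chi(X)=\lcal_{\sigma_1}^j(\chi(X+j\sigma_1))$. Let $\{\im X>y\}$ be the largest half-plane on which $\chi$ is defined with values in $\bcal$. By Liouville's theorem $y>-\infty$.

The set $\Psi^{-1}(\mathcal K)$ is closed in $\C$, the set $\Psi^{-1}(\bcal)$ is open, and both are invariant under integer translations. The formula $\chi(X)=\Psi(\Phi(\chi(X+\sigma_1))-\sigma_1)$ therefore defines $\chi$ near the line $\im X=y$, with values in $\mathcal K$ on that line. By maximality, some point of the line is mapped to $\partial\mathcal K$. The image of a neighborhood of this point has an iterate under $f_0$ which covers $D$. This proves the claim for $\sigma_1$, and continuity gives it for nearby $\sigma$.
\end{proof}

The slope of $b$ in $\C/(\Z+\sigma_1\Z)$ might be rational, so we perform one more implosion. Apply part (2) and Subsection \ref{sub:lav} to the model of $(x_1,\sigma_1)$, with the vector $b$. We obtain quadratic cusps $(x_n,\sigma_n)$ of the family $(\lcal_\sigma)$, at which $b$ is well oriented, with $\sigma_n\to\sigma_1$. Their return maps converge, without rescaling in $z$, to a map with a simple parabolic fixed point. So for large $n$ their parabolic basins contain a common disk $D\subset\bcal$. Thus (T1) holds, and by Lemma \ref{lem:access} so does (T2), with $\epsilon$ independent of $n$.

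Since $b$ is not real, there is a unique real $\theta_n$ such that $\sigma_n+\theta_n\in\R b$. In the normalized parameter at $(x_1,\sigma_1)$, the difference $\sigma_n-\sigma_1$ is asymptotically positive real, whereas $b$ is not real. Hence $\sigma_n-\sigma_1\notin\R b$ for large $n$. So $\theta_n\to\theta_1$ and $\theta_n\ne\theta_1$, and the denominators of the rational $\theta_n$ tend to infinity.

A line of direction $b$ in $\C/(\Z+\sigma_n\Z)$ meets the circle $\R/\Z$ in an orbit of the rotation by $\theta_n$. These lines therefore become arbitrarily dense, and (T3) holds for large $n$. We have found an $\epsilon$-target.

Finally, being an $\epsilon$-target is an open condition. The maps $\lcal_\sigma$ and $\chi_\sigma$ depend continuously on $P$, and the cusp persists, together with any compact subset of its parabolic basin. By compactness of the torus, (T3) already holds for segments of bounded length and slightly smaller disks, so it persists too. This proves (3). \qed

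\end{document}
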